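# Reed–Solomon list decoding up to capacity from two geometric series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brakensiek, Chen, Putterman, Zhang and Zheng proved that Reed–Solomon codes over prime fields can be list decoded up to capacity in deterministic polynomial time, on every evaluation set. We give a short, self-contained proof. Taking as many derivatives as the multiplicity allows removes the remainder variable from the interpolation. Choosing the weight cutoff by an extremal principle removes all lattice-point estimates, leaving two geometric series. We then recover the codewords from the resulting differential equation by Gaussian elimination. The proof treats all rates at once and meets or improves every bound in the original theorem.

## 1. Introduction

### 1.1 The result

**Theorem 1.** Let $0<\theta<1$ and $0<\varepsilon\le 1$. Let $k,A,n$ be positive integers with
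$$k\le(1-\theta)A,\qquad \varepsilon n\le A\le n,$$
and let $\mathbb F$ be a field of characteristic $0$ or at least $k$. Given $n$ distinct points $(\alpha_i,y_i)\in\mathbb F^2$, put
$$\mathcal L=\{P\in\mathbb F[X]:\ \deg P<k,\ \ P(\alpha_i)=y_i\text{ for at least }A\text{ indices }i\}.$$
Then $|\mathcal L|\le n^{O(C)}$, and $\mathcal L$ can be computed deterministically with $n^{O(C)}$ field operations, where
$$C=(32/\varepsilon)^{5/(2\theta)}.$$
The implied constants are absolute.

**Corollary 2.** Consider a Reed–Solomon code of length $n$ and dimension $k$ over a prime field $\mathbb F_q$, with any $q\ge n$ and any evaluation set. Fix a received word.

* **(a) Low rate.** If $\varepsilon\le 32^{-5}$ and $k\le(1-\theta)\varepsilon n$, then at most $n^{O(\varepsilon^{-3/\theta})}$ codewords have agreement at least $\varepsilon n$.
* **(b) All rates.** If $R,\delta\in(0,1)$ and $k\le Rn$, then at most $n^{2^{O(1/\delta)}}$ codewords have agreement at least $(R+\delta)n$.

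In each case these codewords can be found deterministically, in time at most the stated bound multiplied by $\operatorname{polylog}q$.

*Proof.* (a) Take $A=\lceil\varepsilon n\rceil$. Since $32/\varepsilon\le\varepsilon^{-6/5}$, we have $C\le\varepsilon^{-3/\theta}$.

(b) If $R+\delta>1$, the list is empty. Otherwise take $\varepsilon=R+\delta$, $\theta=\delta/\varepsilon$ and $A=\lceil \varepsilon n\rceil$. The function $(32/\varepsilon)^{\varepsilon}$ increases on $(0,1]$, so $C\le 32^{5/(2\delta)}$. ∎

### 1.2 Previous work

Sudan [Sud97] and Guruswami and Sudan [GS99] introduced list decoding by interpolation and reached agreement $\sqrt{nk}$.

Capacity was reached by Brakensiek, Chen, Putterman, Zhang and Zheng. Their main theorem [BCPZZ26, Theorem 4.1] solves the problem of Corollary 2(a) with list size $q^{O(\varepsilon^{-3/\theta})}$ and time $q^{O(\varepsilon^{-12/\theta})}$. It assumes additional lower bounds on $k$ and $q$, and
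$$\varepsilon<\bigl(\theta^3(1-\theta)/768\bigr)^{(5+\theta)/(1-\theta)}.$$
This condition forces $\varepsilon<768^{-5}$, so Corollary 2(a) gives their guarantee in its entire range. Corollary 2(b) contains their all-rates result [BCPZZ26, Corollary 5.1], which uses a padding reduction of Alrabiah, Goyal and Guruswami.

Their central idea, which we keep, is to interpolate a differential equation for the message, using Taylor's formula to relate its unknown derivatives to the received values. They credit a first-order version to a Proximity Prize submission by the user `nasqret`. Their analysis uses simplex volumes, comparisons between volumes and lattice points, a centroid computation with Markov's inequality, and an explicit subspace in the kernel of the constraint map. They solve the differential equation with an algorithm of Kopparty [Kop15].

Jeronimo [Jer26] optimized this analysis to cover all rates, all primes $q\ge n$, and list recovery. Using Bézout's theorem he obtained list size $n^{O(1)}$, with running time $q^{O(1)}$.

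The simplest proof I know of is that of Harsha, Kumar and Saptharishi [HKS26]. It counts the constraints directly and treats all rates at once, over finite fields of characteristic greater than $k$. It retains a variable for the Taylor remainder, a derivative order $d$, and a much larger multiplicity $m$. It rests on estimates for the number of lattice points in a weighted simplex, at a tuned cutoff of order $md/\ln d$. It also uses Kopparty's solver as a black box.

Alrabiah, Goyal and Guruswami [AGG26] show that some hypothesis on the characteristic is necessary. They also show that the list can grow polynomially with $n$, even over prime fields.

### 1.3 What is new

The contribution is the proof, which differs from those above in three ways.

1. **There is no remainder variable.** For multiplicity $m$ we use all derivatives of order less than $m$. Taylor's formula is then exact modulo $T^m$, and each point imposes a single congruence.
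2. **There are no lattice-point estimates.** Let $p(w)$ count the monomials of weight at most $w$. We take the cutoff to be a maximizer of $p(w)z^{-w}$, for a suitable $z>1$. Both inequalities that the interpolation needs then follow by summing a geometric series. The only bound we use on the size of $p$ is that it grows polynomially.
3. **There is no black box.** Section 3 together with Kopparty's solver already proves the theorem of [BCPZZ26]. Section 4 replaces that solver by a short linear-algebra argument, which needs no Bézout theorem, factoring, field extension, or search over the field.

Compared with the main theorems of these three papers, we also obtain running time polynomial in $n$ and $\log q$. The exponent is $2^{O(1/\delta)}$ uniformly in the rate. I make no priority claim for these by-products. There is related quantitative work by Gabizon and by Dao, Kominers and Thaler, which I know only through [HKS26] and [CWYZ26].

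## 2. Parameters and notation

Let $c=\lceil 4/\theta\rceil$, and let $b$ be the least even integer greater than $2\sqrt{n/A}$. Put
$$h=b^c/2,\qquad D=ch,\qquad m=(c-2)h.$$
The interpolation uses only the inequalities
$$b\ge4,\qquad b^2A>4n,\qquad c\theta\ge4. \tag{1}$$
Since $b\le4\sqrt{n/A}\le 4/\sqrt\varepsilon$ and $c\le5/\theta$, we have
$$D\le \tfrac c2\,(16/\varepsilon)^{c/2}\le(32/\varepsilon)^{c/2}\le C.$$
It therefore suffices to prove Theorem 1 with $D$ in place of $C$.

If $k\le D$, we find $\mathcal L$ by interpolating through each of the at most $n^D$ sets of $k$ points with distinct first coordinates. So assume from now on that
$$m<D<k.$$

The integers $1,\dots,k-1$ are invertible in $\mathbb F$. Hence Taylor's formula holds with ordinary derivatives: if $\deg P<k$ and $\alpha\in\mathbb F$, then
$$P(\alpha)=\sum_{j=0}^{k-1}\frac{(\alpha-X)^j}{j!}\,P^{(j)}(X). \tag{2}$$

For a polynomial $H(X,Y_0,Y_1,\dots)$, write
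$$H[P]=H(X,P,P',P'',\dots)\in\mathbb F[X].$$

## 3. Interpolation

In this section, a *monomial* means a monomial in $Y_1,\dots,Y_{m-1}$. The monomial $Y_{j_1}\cdots Y_{j_s}$, with repetitions allowed, has *degree* $s$ and *weight* $j_1+\dots+j_s$. For an integer $w$, let $p(w)$ be the number of monomials of weight at most $w$. In particular, $p(w)=0$ for $w<0$.

**Lemma 3.** There is an integer $W\ge0$ such that:

* **(i)** at least $p(W)/2$ monomials have weight at most $W$ and degree at most $D$;
* **(ii)** $\displaystyle\sum_{s=0}^{m-1}p(W+s)\le \frac{2h^2}{b^2}\,p(W)$.

*Proof.* Let $z=b^{1/h}$, so that $z-1\ge(\ln b)/h\ge1/h$. For $w\ge0$ we have $p(w)\le(w+1)^m$, so $p(w)z^{-w}\to0$. Choose $W\ge0$ maximizing $p(w)z^{-w}$. Then
$$p(W+s)\le z^s\,p(W)\qquad\text{for every integer }s,\text{ positive or negative.} \tag{3}$$

(i) Given a monomial of degree $s$, lower each of its $s$ indices by one and delete the factors whose index becomes $0$. This lowers the weight by $s$. For fixed $s$ the operation is injective, because the number of deleted factors can be recovered from $s$. So at most $p(W-s)$ monomials have weight at most $W$ and degree exactly $s$. By (3), the number with weight at most $W$ and degree greater than $D$ is at most
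$$\sum_{s>D}z^{-s}\,p(W)=\frac{z^{-D}}{z-1}\,p(W)\le hb^{-c}\,p(W)=\frac{p(W)}2.$$

(ii) Again by (3),
$$\sum_{s=0}^{m-1}p(W+s)\le\frac{z^m}{z-1}\,p(W)\le hb^{c-2}\,p(W)=\frac{2h^2}{b^2}\,p(W).\qquad∎$$

**Proposition 4.** Let $V$ be the $\mathbb F$-span of the products
$$X^uY_0^v\mu,\qquad 0\le u<hA,\quad 0\le v<h,\quad \mu\text{ a monomial of degree at most }D.$$
With $n^{O(D)}$ field operations one can find a nonzero $Q\in V$ such that $Q[P]=0$ for every $P\in\mathcal L$.

*Proof.* For $i=1,\dots,n$, impose the condition
$$Q\Bigl(\alpha_i+T,\ \ y_i-\sum_{j=1}^{m-1}\frac{(-T)^j}{j!}Y_j,\ \ Y_1,\dots,Y_{m-1}\Bigr)\equiv0\pmod{T^m} \tag{4}$$
in $\mathbb F[T,Y_1,\dots,Y_{m-1}]$. Together these conditions form a homogeneous linear system in the coefficients of $Q$.

*A nonzero solution exists.* Take $W$ from Lemma 3, and allow only those $\mu$ that have weight at most $W$. By part (i), this leaves at least $h^2A\,p(W)/2$ unknowns.

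In the expression substituted for $Y_0$, each $Y_j$ is accompanied by $T^j$. Hence the coefficient of $T^s$ on the left of (4) involves only monomials of weight at most $W+s$. By part (ii) and (1), the number of equations is at most
$$n\sum_{s=0}^{m-1}p(W+s)\le\frac{2nh^2}{b^2}\,p(W)<\frac{h^2A}{2}\,p(W).$$
There are fewer equations than unknowns.

*Every solution in $V$ works.* Let $P\in\mathcal L$, and suppose $P(\alpha_i)=y_i$. Formula (2) at $X=\alpha_i+T$ gives
$$P(\alpha_i+T)\equiv y_i-\sum_{j=1}^{m-1}\frac{(-T)^j}{j!}P^{(j)}(\alpha_i+T)\pmod{T^m}.$$
Substituting $Y_j=P^{(j)}(\alpha_i+T)$ in (4) therefore shows that $(X-\alpha_i)^m$ divides $Q[P]$.

Distinct points on the graph of $P$ have distinct first coordinates. So $Q[P]$ has at least $mA$ roots, counted with multiplicity. On the other hand, $k\le(1-\theta)A$ and $c\theta\ge4$ give
$$\deg Q[P]<hA+(h+D)k\le 2hA+c(1-\theta)hA\le mA. \tag{5}$$
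Thus $Q[P]=0$.

*Cost.* The algorithm need not know $W$, since it can solve (4) over all of $V$. There are at most $2^{e+m}$ monomials of degree at most $e$. So this system has at most $h^2A\,2^{D+m}$ unknowns and $nm\,2^{D+h+m}$ equations. It can be written down and solved with $n^{O(D)}$ operations. ∎

**Remark (finishing as the earlier proofs do).** We recall Kopparty's theorem [Kop15, Theorem 4.3], in the form stated in [BCPZZ26]. Let $q$ be prime with $q\ge k>d$. Let $Q\in\mathbb F_q[X,Y_0,\dots,Y_d]$ be nonzero, with degree less than $q$ in each $Y_j$ and $(1,k-1,\dots,k-d-1)$-weighted degree less than $q^2$. Then $Q[P]=0$ has at most $q^{4d+6}$ solutions of degree less than $k$, and they can be found in time $q^{O(d+1)}$. The original statement uses Hasse derivatives, which here amounts to rescaling each $Y_j$ by $j!$.

For prime $q\ge n$, our $Q$ meets these hypotheses with $d=m-1$. Its degree in each $Y_j$ is at most $D<q$, and its weighted degree is less than $mA\le q^2$ by the computation in (5). This gives time and list size $q^{O(C)}$, which already proves the guarantees of [BCPZZ26, Theorem 4.1 and Corollary 5.1].

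The next section proves the stronger Theorem 1 without using this remark.

## 4. Recovering the list by linear algebra

A polynomial in $\mathcal L$ is determined by the set of points through which it passes. We show that these sets are zero patterns of $n$ polynomials in few variables, and we enumerate the patterns.

Let $g_1,\dots,g_n\in\mathbb F[X,Y_0,\dots,Y_{m-1}]$. The *pattern* of $P\in\mathbb F[X]$ is the word $\sigma\in\{0,1\}^n$ with $\sigma_i=0$ exactly when $g_i[P]=0$.

**Lemma 5.** Suppose each $g_i$ has total degree at most $E$, where $E\ge1$. Put $M=(nE+1)^{m+1}$. With $M^{O(1)}$ field operations one can compute a set of at most $M$ words that contains the pattern of every $P\in\mathbb F[X]$.

*Proof.* For a word $\sigma$ of length $t\le n$, put $g^\sigma=\prod_{i\le t:\ \sigma_i=1}g_i$. All these products lie in the space of polynomials of degree at most $nE$, whose dimension is at most $M$.

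Start with the empty word and repeat the following round $n$ times:

1. Extend each current word by $0$ and by $1$.
2. List the resulting words in decreasing lexicographic order.
3. Keep a word $\sigma$ exactly when $g^\sigma$ is not in the $\mathbb F$-span of the products $g^\tau$ with $\tau$ earlier in the list.

The kept products are linearly independent. So at most $M$ words survive each round, and a round costs $M^{O(1)}$ operations.

We show by induction that every prefix $\sigma$ of the pattern of $P$ survives. By the induction hypothesis, $\sigma$ appears in the list for its round. Each earlier word $\tau$ has a position $i$ with $\tau_i=1$ and $\sigma_i=0$, so $g^\tau[P]=0$. But $g^\sigma[P]$ is a product of nonzero polynomials, and hence is nonzero. Since $H\mapsto H[P]$ is linear, $\sigma$ is kept. ∎

**Proof of Theorem 1.** Take $Q$ from Proposition 4. Its degree in each $Y_j$ is less than $k$. Its total degree is less than $hA+h+D\le mA\le n^2$.

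*Step 1: reduce to nonsingular solutions.* Put $Q_0=Q$. As long as $Q_t$ involves some $Y_j$, let $Q_{t+1}$ be its partial derivative with respect to the $Y_j$ of largest index that occurs. This derivative is nonzero, because $1,\dots,k-1$ are nonzero in $\mathbb F$.

After at most $n^2$ steps we reach a nonzero polynomial in $X$ alone. Every $P\in\mathcal L$ satisfies $Q_0[P]=0$, so for some $t$ it satisfies
$$Q_t[P]=0,\qquad Q_{t+1}[P]\ne0. \tag{6}$$

We treat each $t$ separately. Write $G=Q_t\in\mathbb F[X,Y_0,\dots,Y_r]$ and $S=Q_{t+1}=\partial G/\partial Y_r$. Below, $P$ is any polynomial of degree less than $k$ satisfying (6). The polynomials we construct do not depend on $P$.

*Step 2: express every derivative of $P$ through $P,\dots,P^{(r)}$.* For $H\in\mathbb F[X,Y_0,\dots,Y_r]$, define
$$\dot H=\frac{\partial H}{\partial X}+\sum_{j=0}^{r-1}Y_{j+1}\frac{\partial H}{\partial Y_j},\qquad H^*=S\,\dot H-\dot G\,\frac{\partial H}{\partial Y_r}.$$
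The chain rule says that
$$(H[P])'=\dot H[P]+\frac{\partial H}{\partial Y_r}[P]\cdot P^{(r+1)}.$$
For $H=G$ it gives $S[P]\,P^{(r+1)}=-\dot G[P]$. Therefore, for every $H$,
$$H^*[P]=S[P]\cdot(H[P])',\qquad \deg H^*\le\deg H+n^2.$$

Define $N_0=Y_0$ and $N_{j+1}=S\,N_j^*-2j\,N_j\,S^*$. We claim that
$$N_j[P]=S[P]^{2j}\,P^{(j)},\qquad \deg N_j\le1+2jn^2. \tag{7}$$
Both statements hold for $j=0$, and each step raises the degree by at most $2n^2$. Writing $f=S[P]$, the inductive step for the identity is
$$N_{j+1}[P]=f^2\bigl(f^{2j}P^{(j)}\bigr)'-2j\,f^{2j+1}f'\,P^{(j)}=f^{2j+2}P^{(j+1)}.$$

*Step 3: enumerate the agreement sets.* For $i=1,\dots,n$, put
$$g_i=\sum_{j=0}^{k-1}\frac{(\alpha_i-X)^j}{j!}\,S^{2(k-j)}N_j\ -\ y_i\,S^{2k}.$$
These polynomials have at most $m+1$ variables and total degree at most $2kn^2+k\le3n^3$. They can be computed with $n^{O(m)}$ operations. By (7) and Taylor's formula (2),
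$$g_i[P]=S[P]^{2k}\,\bigl(P(\alpha_i)-y_i\bigr).$$
Since $S[P]\ne0$, the zeros of the pattern of $P$ are exactly the indices with $P(\alpha_i)=y_i$.

Apply Lemma 5 with $E=3n^3$. For each word it returns, take the points indexed by its first $k$ zeros. Discard the word if it has fewer than $k$ zeros, or if two of these points share a first coordinate. Otherwise interpolate a polynomial of degree less than $k$ through the points, and output it if it has at least $A$ agreements.

Every $P\in\mathcal L$ satisfying (6) is output, because its pattern is among the words and has at least $A\ge k$ zeros. Running over all $t$ and removing duplicates therefore gives exactly $\mathcal L$. In particular,
$$|\mathcal L|\le n^2(3n^4+1)^{m+1}.$$
Since $m<D\le C$, both the list size and the total number of field operations are $n^{O(C)}$. ∎

## 5. Sources of the ideas

Interpolation with multiplicities is from [GS99]. The hidden derivatives, the Taylor substitution, and the use of both a weight cutoff and a degree cutoff are from [BCPZZ26]. Counting the constraints directly by weight is as in [HKS26].

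The choice of $W$ in Lemma 3 is a form of the standard ball-growing argument. The injection in that lemma is the classical removal of the first column of a Ferrers diagram.

Steps 1 and 2 of Section 4 use the classical separant of differential algebra. The reduction to nonsingular solutions appears in [Kop15]. Polynomial degree bounds for the resulting rational expressions, combined with the agreement equations, are used in [Jer26].

Lemma 5 is an algorithmic version of the zero-pattern bound of Rónyai, Babai and Ganapathy [RBG01]. Its round-by-round pruning to a basis is in the spirit of Raz and Shpilka [RS05].
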